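\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\on}{\operatorname}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\Geq}{G^{\on{eq}}}
\newcommand{\lgeq}{\mathfrak{g}^{\on{eq}}}

\title{Autoequivalences of Calabi-Yau threefolds and mirror monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every symplectic automorphism of the numerical Grothendieck group of a general quintic threefold comes from a derived autoequivalence, and we give criteria for surjectivity and for arithmeticity on arbitrary Calabi-Yau threefolds. This disproves Kontsevich's conjecture, as formulated by Lunts, that the autoequivalences act on cohomology through the mirror monodromy group up to finite groups. We also prove Lunts's conjecture on the N\'eron-Severi Lie algebra in dimension three.
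\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper computes the group through which the derived autoequivalences of a very general quintic threefold act on its cohomology. The answer is as large as the Euler form and the Hodge structure allow, and it is much larger than mirror symmetry was expected to predict.

For a smooth projective variety $X$, let $\Geq(X)$ be the image of $\on{Aut}D^b(X)$ in $\on{GL}(H^*(X,\Q))$, and let $\lgeq(X)$ be the Lie algebra of its Zariski closure. Two conjectures on these objects, for varieties with trivial canonical bundle, are formulated by Lunts in \cite{Lun}. The first goes back to Kontsevich, see also \cite{Hor,BH}.

\smallskip
(K) For a pair of mirror families, the monodromy group of one family and the group $\Geq$ of a very general member of the other are isomorphic up to finite groups.

(L) The N\'eron-Severi Lie algebra $\mathfrak{g}_{\on{NS}}(X)$ of \cite{LL} is contained in $\lgeq(X)$.
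\smallskip

Both hold for abelian varieties and K3 surfaces, and (L) also holds for Calabi-Yau hypersurfaces in projective space (\cite{GLO,Lun}). For abelian varieties and K3 surfaces the group $\Geq(X)$ is completely understood (\cite{Orl,GLO,HMS}). To our knowledge it has not been determined for any simply connected Calabi-Yau threefold. We decide both conjectures in dimension three: (K) is false and (L) is true.

The autoequivalences that we use for (K) are not new. They are tensor products with line bundles, and the twists of Seidel-Thomas (\cite{ST}) along line bundles and along rigid rational curves. On the mirror side, Lagrangian rational homology spheres corresponding to the lines of the quintic, and the Dehn twists along them, are studied by Mak-Ruddat (\cite{MR}). Our task is to identify the group generated by the resulting transvections, a problem of the same kind as in Janssen's theory of vanishing lattices (\cite{Jan}).

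There are three steps. The twists along line bundles generate a Zariski dense subgroup of the symplectic group. Two commuting transvections in independent directions then force finite index, by a criterion of Singh-Venkataramana (\cite{SV}) in the form given by Bajpai-Dona-Nitsche (\cite{BDN}), and a single rigid rational curve supplies such a pair. To obtain the whole group we need the transvection along the class of a point, although a skyscraper sheaf is not spherical. One curve gives only the square of this transvection, but a line and a conic together give the transvection itself.

We now state the results. Let $N(X)$ be the numerical Grothendieck group with its Euler form.

\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau threefold, and $\Gamma_X\subset\Sp(N(X))$ the subgroup generated by spherical twists and tensor products with line bundles.

(1) The group $\Gamma_X$ is Zariski dense.

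(2) It has finite index if $X$ contains a $(-1,-1)$-curve, or if $X$ has a line bundle $L$, not numerically trivial, with $|\chi(L)|\leq 2$. Such an $L$ exists if $X$ has Picard number at least $15$, or if $X$ maps onto a curve.

(3) Assume that the $(-1,-1)$-curves generate $H_2(X,\Z)/\on{tors}$, and that no line bundle has odd degree on all of them. Then $N(X)$ is unimodular and $\Gamma_X=\Sp(N(X))$.
\end{theorem}

For the quintic this gives a complete answer. It should be contrasted with the theorem of Brav-Thomas (\cite{BT}) that the mirror monodromy group is virtually free.

\begin{theorem}\label{quintic}
Let $X\subset\mathbb{P}^4$ be a general quintic threefold.

(1) The map $\on{Aut}D^b(X)\to\Sp(N(X))\cong\Sp_4(\Z)$ is surjective. Every primitive element of $N(X)$ is the class of a spherical object.

(2) If $X$ is very general, then $\Geq(X)=\Sp_4(\Z)\times\{\pm1\}$, where the second factor acts on $H^3(X,\Q)$.

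(3) The group $\Geq(X)$ is not isomorphic up to finite groups to the monodromy group of the mirror quintic family. Hence (K) is false.
\end{theorem}

One might try to repair (K) by comparing only Zariski closures, by keeping only autoequivalences that exist on the whole family, or by replacing monodromy with diffeomorphisms of the mirror, in the spirit of \cite{Sze}. None of these changes works for the Enriques Calabi-Yau threefolds, which form a self-mirror family (\cite{FHSV,HK}) and have infinite fundamental group.

\begin{theorem}\label{enriques}
Let $X$ and $X^{\vee}$ be Enriques Calabi-Yau threefolds.

(1) The twists along line bundles generate a subgroup of finite index in $\Sp(N(X))$, and $N(X)$ has rank $24$.

(2) The homeomorphisms of $X^{\vee}$ act on $H^3(X^{\vee},\Q)\cong\Q^{12}\otimes\Q^2$ through $\on{GL}_{12}\times\on{GL}_2$. Under no linear isomorphism $H^{\on{ev}}(X,\Q)\cong H^3(X^{\vee},\Q)$ does a nonzero power of the twist along $\cO_X$ correspond to a homeomorphism.
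\end{theorem}

In the positive direction we have the following.

\begin{theorem}\label{lunts}
The inclusion $\mathfrak{g}_{\on{NS}}(X)\subset\lgeq(X)$ holds for every smooth projective threefold with trivial canonical bundle. It also holds, in any dimension, for every quotient of an abelian variety by a finite group acting freely.
\end{theorem}

\begin{remark}
Nothing here conflicts with the weaker prediction that every monodromy operator comes from an autoequivalence, which is the direction studied in \cite{Hor,BH}. We do not determine $\Geq$ for special quintics, and we do not prove (L) in general in dimension at least four.
\end{remark}

\subsection*{Conventions}
Varieties are connected and defined over $\mathbb{C}$. A Calabi-Yau threefold is a smooth projective threefold with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. A $(-1,-1)$-curve is a smooth rational curve with normal bundle $\cO(-1)^{\oplus2}$. Isomorphism up to finite groups is the equivalence relation generated by homomorphisms with finite kernel and image of finite index. The action of Fourier-Mukai functors on cohomology is normalized by the Mukai vector $v(E)=\on{ch}(E)\sqrt{\on{td}_X}$, as in \cite[chapter 5]{Huy}.

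\section{Groups generated by transvections}

This section contains no geometry. We fix a lattice $N$ with a nondegenerate integral alternating form $\langle\ ,\ \rangle$ and a subgroup $\Gamma\subset\Sp(N)$, and we put $V=N\otimes\Q$. We identify $\on{Sym}^2V$ with $\mathfrak{sp}(V)$, equivariantly for $\Sp(V)$, by
\[
(xy)(z)=\langle x,z\rangle y+\langle y,z\rangle x.
\]
The transvection along $x$ is
\[
t_x=\exp(-x^2/2):\ z\longmapsto z-\langle x,z\rangle x.
\]
If $P\subset V$ is isotropic, the composite of any two operators in $\on{Sym}^2P$ is zero. In particular
\begin{equation}\label{sum}
t_{x+y}=t_xt_y\exp(-xy)\qquad\text{if }\langle x,y\rangle=0.
\end{equation}
The rule $[\xi,xy]=\xi(x)y+x\xi(y)$ gives
\begin{align}
[x^2,y^2]&=4\langle x,y\rangle\,xy,\label{b1}\\
[xy,xy']&=\langle y,y'\rangle\,x^2&&\text{if }y,y'\in x^{\perp},\label{b2}\\
[ax,a'y]&=xy&&\text{if }\langle a,a'\rangle=1,\ x,y\in\{a,a'\}^{\perp},\ \langle x,y\rangle=0.\label{b3}
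\end{align}
In (\ref{b2}) and (\ref{b3}) the bracket commutes with both of its entries. For nilpotent operators $\xi,\eta$ that commute with $[\xi,\eta]$, the operators $\xi+\eta$ and $[\xi,\eta]$ are nilpotent, and
\begin{equation}\label{bch}
e^{\xi}e^{\eta}e^{-\xi}e^{-\eta}=e^{[\xi,\eta]},\qquad
e^{\xi}e^{\eta}=e^{\xi+\eta}e^{[\xi,\eta]/2}.
\end{equation}

\begin{definition}
Let $\cN=\cN(\Gamma)$ be the set of nilpotent $\xi\in\mathfrak{sp}(V)$ such that $\exp(m\xi)\in\Gamma$ for some integer $m\geq1$. For $0\neq x\in V$, let
\[
W_x=\{y\in x^{\perp}\ :\ xy\in\cN\}.
\]
\end{definition}

The set $\cN$ is stable under rational scalars and under conjugation by $\Gamma$. If $\xi,\eta\in\cN$ commute with their bracket, then (\ref{bch}), applied to sufficiently divisible multiples, shows that $[\xi,\eta]$ and $\xi+\eta$ belong to $\cN$.

\begin{lemma}\label{W}
Let $0\neq x\in V$.

(1) The set $W_x$ is a vector subspace. If it is not isotropic, then $x^2\in\cN$.

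(2) Let $u\in x^{\perp}$ with $u^2\in\cN$. If $\langle u,y\rangle\neq0$ for some $y\in W_x$, then $u\in W_x$.
\end{lemma}

\begin{proof}
Part (1) follows from (\ref{b2}) and the preceding paragraph. For (2), choose $m\geq1$ with $\gamma=\exp(mu^2)\in\Gamma$. Since $\gamma$ fixes $x$, it preserves $W_x$. Thus $W_x$ contains $\gamma y-y=2m\langle u,y\rangle u$.
\end{proof}

The next proposition is the arithmeticity criterion of \cite{SV,BDN}. We include a direct proof. It uses the theorem of Tits (\cite{Tit}) that, for $g\geq2$ and $m\geq1$, the $m$-th powers of the standard root elements generate a subgroup of finite index in $\Sp_{2g}(\Z)$.

\begin{proposition}\label{arith}
Assume that $\Gamma$ is Zariski dense in $\Sp(V)$, and that there are linearly independent $a,b\in V$ with $\langle a,b\rangle=0$ and $a^2,b^2\in\cN$. Then $\Gamma$ has finite index in $\Sp(N)$.
\end{proposition}

\begin{proof}
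Let $P$ be the isotropic plane spanned by $a$ and $b$. Its existence implies $\dim V\geq4$. We first show that $\on{Sym}^2P\subset\cN$. By density there is $w\in\Gamma a$ with $\langle w,a\rangle\neq0$ and $\langle w,b\rangle\neq0$, and we have $w^2\in\cN$. We rescale $a$ and $b$ so that both pairings equal $1$, and put $z=a-b$. Then $w\in z^{\perp}$, and $a+b\in W_z$ because $z(a+b)=a^2-b^2$. As $\langle w,a+b\rangle=2$, lemma \ref{W} gives first $w\in W_z$ and then $z^2\in\cN$. The commuting elements $a^2,b^2,z^2$ span $\on{Sym}^2P$, which proves the claim.

Next we show that $W_a=a^{\perp}$. For $g\in\Sp(V)$ let
\[
u(g)=\langle a,gb\rangle\,ga-\langle a,ga\rangle\,gb\ \in\ gP\cap a^{\perp}.
\]
For $\gamma\in\Gamma$ we have $u(\gamma)^2\in\cN$, and we know that $b\in W_a$. Let $\lambda$ be a linear form on $a^{\perp}$ that vanishes on $W_a$. By lemma \ref{W} (2), the identity
\[
\langle u(g),b\rangle\,\lambda(u(g))=0
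\]
holds for $g\in\Gamma$, hence for all $g\in\Sp(V)$.

Every $u\in a^{\perp}\setminus\Q a$ is of the form $u(g)$. Indeed, choose $y\in u^{\perp}$ with $\langle a,y\rangle=1$, and use Witt's theorem to find $g$ with $ga=u$ and $gb=y$. So the product of the linear forms $\langle-,b\rangle$ and $\lambda$ vanishes on $a^{\perp}$. The first factor is nonzero because $b\notin\Q a$. Therefore $\lambda=0$, and $W_a=a^{\perp}$.

Finally, choose a multiple $a'$ of a vector in $\Gamma a$ with $\langle a,a'\rangle=1$. Then $W_{a'}=a'^{\perp}$. Complete $a,a'$ to a symplectic basis $\mathcal{B}$ of $V$. The root vectors of $\mathfrak{sp}(V)$ are the products $xy$ with $x,y\in\mathcal{B}$ and $\langle x,y\rangle=0$. Those involving $a$ or $a'$ lie in $\cN$ by what we have proved, and the others lie in $\cN$ by (\ref{b3}). By the theorem of Tits, $\Gamma$ contains a subgroup of finite index in $\Sp(\Z\mathcal{B})$. The latter group is commensurable with $\Sp(N)$.
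\end{proof}

We now give an integral criterion. In the application $o$ is the class of the structure sheaf, $p$ is the class of a point, and $B$ is the lattice of curve classes.

\begin{proposition}\label{onto}
Assume that $N$ is unimodular. Let $o,p\in N$ with $\langle o,p\rangle=1$, let $N_0\subset N$ be their orthogonal complement, and let $B\subset N_0$ be a sublattice equal to its own orthogonal complement in $N_0$. Assume the following.

(1) The group $\Gamma$ contains $t_o$.

(2) There is a generating set $R$ of $B$ with $t_{c+kp}\in\Gamma$ for all $c\in R$ and $k\in\Z$, and there is an integral relation $\sum_{c\in R}n_cc=0$ with $\sum n_c$ odd.

(3) There is a set of elements $g\in\Gamma$ with $gp=p$ and $(g-1)B\subset\Z p$, such that the vectors $go-o$ together with $B$ and $p$ generate $\Z p\oplus N_0$.

Then $\Gamma=\Sp(N)$.
\end{proposition}

\begin{proof}
By (\ref{sum}) we have $t_c^{-1}t_{c\mp p}=\exp(\pm pc)\,t_p\in\Gamma$ for $c\in R$, and all these elements commute. Multiplying the two signs gives $t_p^2\in\Gamma$. The relation in (2) gives
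\[
t_p^{\sum n_c}=\prod_c\bigl(\exp(pc)\,t_p\bigr)^{n_c}\in\Gamma.
\]
Hence $t_p\in\Gamma$. The transvections $t_o$ and $t_p$ generate the group $\on{SL}_2(\Z)$ of the plane $\Z o\oplus\Z p$, acting trivially on $N_0$. In particular there is $w\in\Gamma$ with $wp=o$ and $w|_{N_0}=\on{id}$.

Let $Y=\{y\in N_0:\exp(py)\in\Gamma\}$. By (\ref{b2}) and (\ref{bch}),
\[
\exp(py)\exp(py')=\exp\bigl(p(y+y')\bigr)\,t_p^{-\langle y,y'\rangle},
\]
so $Y$ is a subgroup. It contains $R$, hence $B$. Conjugation by $w$ shows that $\exp(oy)\in\Gamma$ for $y\in Y$.

By (\ref{b3}) and (\ref{bch}) we now get $\exp(bb')\in\Gamma$ for all $b,b'\in B$. Then (\ref{sum}) gives $t_b\in\Gamma$ for all $b\in B$. Let $U\subset\Sp(N_0)$ be the subgroup acting trivially on $B$, which we let act trivially on $o$ and $p$. It is the additive group of symmetric tensors in $B\otimes B$, and it is generated by the $t_b$. Thus $U\subset\Gamma$.

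We claim that $Y=N_0$. Let $g$ be as in (3), and write $go=o-y+kp$ with $y\in N_0$. On $p^{\perp}/\Z p\cong N_0$ the element $g$ induces some $u\in U$. Both $gu^{-1}$ and $\exp(py)\,t_p^k$ fix $p$, act trivially on $p^{\perp}/\Z p$, and send $o$ to $o-y+kp$.

An isometry $g'$ with the first two properties is determined by $g'o$. Indeed, $g'z=z+\mu(z)p$ for $z\in N_0$, and $\langle g'o,g'z\rangle=0$ determines $\mu(z)$. Hence $\exp(py)\,t_p^k=gu^{-1}\in\Gamma$ and $y\in Y$. By (3), these vectors $y$ and $B$ generate $N_0$, which proves the claim.

Let $x\in N_0$. The element $\exp(-px)\in\Gamma$ sends $o$ to $o+x$, so
\[
t_ot_x\exp(-ox)=t_{o+x}\in\Gamma.
\]
Therefore $t_x\in\Gamma$, and by (\ref{sum}) also $\exp(xy)\in\Gamma$ for orthogonal $x,y\in N_0$. We have now found in $\Gamma$ all the elementary symplectic matrices for a symplectic basis of $N$ extending $o,p$. They generate $\Sp(N)$.
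\end{proof}

\section{Spherical twists on Calabi-Yau threefolds}

Let $X$ be a Calabi-Yau threefold of Picard number $\rho$. We have $H^1(X,\Q)=H^5(X,\Q)=0$. Serre duality gives $H^2(X,\cO_X)=0$, so every class in $H^2(X,\Z)$ is the first Chern class of a line bundle. It also shows that the Euler form $\langle E,F\rangle=\chi(E,F)$ is alternating.

\begin{lemma}\label{span}
The Mukai vectors of line bundles span $H^{\on{ev}}(X,\Q)$. The Mukai vector identifies $N(X)$ with a lattice of full rank $2\rho+2$ in $H^{\on{ev}}(X,\Q)$.
\end{lemma}

\begin{proof}
The span of the classes $e^{kD}$, for $k\in\Z$, contains every power of the divisor class $D$. By polarization, the Chern characters of line bundles span the subring generated by $H^2(X,\Q)$. By hard Lefschetz this subring is $H^{\on{ev}}(X,\Q)$. Multiplication by $\sqrt{\on{td}_X}$ is invertible, so the first claim follows. The second holds because, by Riemann-Roch, the Euler form is the pullback of the nondegenerate Mukai pairing.
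\end{proof}

We recall what we need from \cite{ST}, see also \cite[section 8.1]{Huy}. An object $E\in D^b(X)$ is spherical if $\on{Ext}^*(E,E)\cong\mathbb{C}\oplus\mathbb{C}[-3]$. It defines an autoequivalence $T_E$, which acts on $H^{\on{ev}}(X,\Q)$ by the transvection along $v(E)$ and on $H^3(X,\Q)$ by the identity. Line bundles are spherical, and so are the sheaves $\cO_C(k)$ for a $(-1,-1)$-curve $C$. Tensor product with a line bundle also acts trivially on $H^3(X,\Q)$, since $H^5(X,\Q)=0$. Hence
\begin{equation}\label{incl}
\Gamma_X\times\{\on{id}_{H^3}\}\subset\Geq(X).
\end{equation}

Let $\Gamma_X^0\subset\Gamma_X$ be the subgroup generated by the twists along line bundles. We write $o=[\cO_X]$, and $p$ for the class of a point.

\begin{proposition}\label{dense}
The group $\Gamma_X^0$ is Zariski dense in $\Sp(N(X)\otimes\Q)$.
\end{proposition}

\begin{proof}
Let $\mathfrak{g}$ be the Lie algebra of the Zariski closure, and put $v(D)=e^D\sqrt{\on{td}_X}$. For integral classes $D,D'$ the algebra $\mathfrak{g}$ contains $v(D)^2$ and $v(D')^2$. Let $\lambda$ be a linear form on $\on{Sym}^2H^{\on{ev}}(X,\Q)$ that vanishes on $\mathfrak{g}$. By (\ref{b1}),
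\[
\langle v(D),v(D')\rangle\cdot\lambda\bigl(v(D)v(D')\bigr)=0,
\]
where $v(D)v(D')$ is the symmetric product. Both factors are polynomials in $(D,D')$. The first has leading term $(D'-D)^3/6$, so it is nonzero, and the second must vanish identically. By lemma \ref{span} the products $v(D)v(D')$ span the symmetric square, hence $\lambda=0$.
\end{proof}

\begin{proposition}\label{finite}
(1) If $X$ contains a $(-1,-1)$-curve, then $\Gamma_X$ has finite index in $\Sp(N(X))$.

(2) If there is a line bundle $L$, not numerically trivial, with $|\chi(L)|\leq2$, then $\Gamma_X^0$ has finite index in $\Sp(N(X))$.

(3) The hypothesis of (2) holds if $\rho\geq15$, or if $X$ maps onto a curve.
\end{proposition}

\begin{proof}
By proposition \ref{dense}, for (1) and (2) it suffices to find $a,b$ as in proposition \ref{arith}. In (1) we take $a=[\cO_C]$ and $b=[\cO_C(1)]=a+p$.

In (2), the classes $o$ and $[L]$ are independent, and $\langle o,[L]\rangle=\chi(L)$. If $\chi(L)=0$ we take $a=o$ and $b=[L]$. Otherwise they span a symplectic plane $H$. The transvections $t_o$ and $t_{[L]}$ act trivially on $H^{\perp}$, and in the basis $o,[L]$ they have matrices
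\[
\begin{pmatrix}1&-\chi(L)\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\\chi(L)&1\end{pmatrix}.
\]
For $|\chi(L)|\in\{1,2\}$ these generate a subgroup of finite index in $\on{SL}_2(\Z)$. Thus $a^2\in\cN(\Gamma_X^0)$ for every $a\in H$. By lemma \ref{span} some line bundle has a class $b\notin H$, and we choose $0\neq a\in H\cap b^{\perp}$.

For (3), recall that $\chi(L)=D^3/6+c_2(X)\cdot D/12$ with $D=c_1(L)$. By \cite{HB}, a rational cubic form in at least $14$ variables has a nontrivial rational zero. If $\rho\geq15$, we apply this to $D\mapsto D^3$ on $c_2(X)^{\perp}$ and obtain $L$ with $\chi(L)=0$. If $X$ maps onto a curve, let $F$ be a general fibre of the Stein factorization. It is a K3 or abelian surface with trivial normal bundle, so $\chi(\cO_X(F))=\chi(\cO_F)\in\{0,2\}$.
\end{proof}

\begin{proposition}\label{full}
Assume that the $(-1,-1)$-curves generate $H_2(X,\Z)/\on{tors}$, and that no line bundle has odd degree on all of them. Then $N(X)$ is unimodular and $\Gamma_X=\Sp(N(X))$.
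\end{proposition}

\begin{proof}
We have $\langle o,p\rangle=1$, and the orthogonal complement $N_0$ of $o$ and $p$ consists of the classes with rank and Euler characteristic zero. Let $R\subset N_0$ be the set of classes $[\cO_C(-1)]$, for $C$ a $(-1,-1)$-curve, and let $B$ be the subgroup it generates. Since $\on{ch}(\cO_C(-1))=[C]$, the Chern character identifies $B$ with $H_2(X,\Z)/\on{tors}$. Riemann-Roch gives
\begin{equation}\label{pair}
\langle x,b\rangle=-c_1(x)\cdot b\qquad(x\in N_0,\ b\in B).
\end{equation}

The map $c_1:N_0\to H^2(X,\Z)/\on{tors}$ is surjective, as one sees from the classes $[L]-o-\chi(L)p$. If $x$ lies in its kernel, then $\on{ch}(x)$ is a class $\beta\in H^4(X,\Q)$, and $c_1(L)\cdot\beta=-\langle[L],x\rangle$ is an integer for every $L$. Hence $\beta\in H_2(X,\Z)/\on{tors}$, that is, $x\in B$. By (\ref{pair}), the lattice $B$ is isotropic and the pairing induces an isomorphism $N_0/B\cong\on{Hom}(B,\Z)$. So $N_0$ and $N(X)$ are unimodular, and $B$ is its own orthogonal complement in $N_0$.

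We check the three conditions of proposition \ref{onto}. Condition (1) holds because $\cO_X$ is spherical.

For (2), if $c=[\cO_C(-1)]$, then $c+kp$ is the class of the spherical object $\cO_C(k-1)$. Suppose that every relation among the elements of $R$ had even coefficient sum. Then some homomorphism $B\to\Z/2$ would send all of $R$ to $1$. It would lift to $\on{Hom}(B,\Z)=H^2(X,\Z)/\on{tors}$ and give a line bundle of odd degree on every $(-1,-1)$-curve, contrary to the hypothesis.

For (3) we take the tensor products with line bundles $L$. They fix $p$, send $c$ to $c+(L\cdot C)p$, and send $o$ to $[L]$. We have just seen that the classes $[L]-o$ generate $\Z p\oplus N_0$ modulo $\Z p\oplus B$.
\end{proof}

Propositions \ref{dense}, \ref{finite} and \ref{full} together prove theorem \ref{main}.

\begin{corollary}\label{ci}
Let $X$ be a general complete intersection threefold of type $(5)$, $(2,4)$, $(3,3)$, $(2,2,3)$ or $(2,2,2,2)$. Then $\Gamma_X=\Sp(N(X))\cong\Sp_4(\Z)$, and every primitive element of $N(X)$ is the class of a spherical object.
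\end{corollary}

\begin{proof}
Such an $X$ contains $(-1,-1)$-curves of degrees $1$ and $2$. For the quintic this is proved in \cite{Kat}, and for the other types see \cite{Ogu,EJS}. By the Lefschetz hyperplane theorem a line generates $H_2(X,\Z)$, and every line bundle has even degree on a conic. So proposition \ref{full} applies. The last claim holds because $\Sp_4(\Z)$ is transitive on primitive vectors and $\cO_X$ is spherical.
\end{proof}

\section{Comparison with the monodromy of the mirror quintic}

The mirror quintic family of \cite{CdGP} has $b_3=4$. Up to finite index, its monodromy on $H^3$ is the hypergeometric group with parameters $(\frac15,\frac25,\frac35,\frac45)$ and $(0,0,0,0)$. We use the theorem of \cite{BT} that this hypergeometric group is the free product $\Z*\Z/5$.

\begin{proof}[Proof of theorem \ref{quintic}]
Part (1) is contained in corollary \ref{ci}.

For (2), by (\ref{incl}) the group $\Geq(X)$ contains $\Sp_4(\Z)\times\{1\}$, and the shift acts by $(-1,-1)$. Conversely, an autoequivalence preserves $N(X)$, the parity of the degree, the Mukai pairing and the spaces $\bigoplus_{i-j=k}H^{i,j}(X)$, see \cite[propositions 5.39 and 5.44]{Huy}. So it acts on $H^3(X,\Q)$ by a Hodge isometry.

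For very general $X$, every Hodge endomorphism of $H^3(X,\Q)$ commutes with a finite index subgroup of the monodromy group of the universal family of smooth quintics. That group is Zariski dense in $\Sp(H^3(X,\Q))$ by \cite{Bea86}. The endomorphism is therefore a scalar, and the only Hodge isometries are $\pm1$.

For (3), we use that containing a copy of $\Z^2$ is invariant under isomorphism up to finite groups. The only point to check is that an extension of $\Z^2$ by a finite group contains $\Z^2$. This holds because suitable powers of lifts of the two generators commute.

The group $\Geq(X)$ contains $\Z^2$ by (1) and (\ref{incl}). The monodromy of the mirror family on even cohomology is finite, because $h^{2,0}=0$ and the primitive part of $H^2$ is a definite lattice. Hence the full monodromy group is isomorphic up to finite groups to $\Z*\Z/5$. This group is virtually free and does not contain $\Z^2$.
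\end{proof}

The proof of surjectivity singles out one line and one conic. The failure of (K) does not depend on such a choice. A general quintic contains exactly $2875$ lines, all of them $(-1,-1)$-curves (\cite{Kat}). They are pairwise disjoint, since pairs of incident lines in $\mathbb{P}^4$ form a family of dimension $10$, and containing such a pair imposes $11$ independent conditions on a quintic. The twists $T_{\cO_\ell}$ therefore commute, and their composite $T_{\on{lines}}$ does not depend on an ordering of the lines.

\begin{proposition}
For a general quintic $X$, the three autoequivalences $-\otimes\cO_X(1)$, $T_{\cO_X}$ and $T_{\on{lines}}$ generate a subgroup of finite index in $\Sp(N(X))$.
\end{proposition}

\begin{proof}
By conjugation the subgroup contains $\Gamma_X^0$, so it is Zariski dense. It also contains the $2875$-th powers of the transvections along $[\cO_\ell]$ and $[\cO_\ell(1)]$. We conclude by proposition \ref{arith}.
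\end{proof}

\section{Comparison with homeomorphisms of the Enriques threefold}

An Enriques Calabi-Yau threefold is a quotient $X=(S\times E)/\tau$, where $S$ is a K3 surface with a fixed point free involution $\iota$, $E$ is an elliptic curve, and $\tau=(\iota,-1)$. The invariant and anti-invariant parts of $H^2(S,\Q)$ have dimensions $10$ and $12$, so $\rho(X)=11$.

\begin{proof}[Proof of theorem \ref{enriques}]
Let $L$ be the pullback to $X$ of an ample line bundle on $S/\iota$. Its pullback to $S\times E$ has the form $M\boxtimes\cO_E$, so
\[
2\chi(L)=\chi(M)\chi(\cO_E)=0.
\]
Part (1) follows from proposition \ref{finite} (2) and lemma \ref{span}.

For (2), write $X^{\vee}=(S\times E)/\tau$. Its fundamental group is $\Z^2\rtimes\{\pm1\}$. The subgroup $\Z^2$ consists of the elements whose order is not $2$, so it is characteristic. Hence every homeomorphism of $X^{\vee}$ lifts to a homeomorphism of $S\times E$ commuting with $\tau$.

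Let $T$ be the anti-invariant part of $H^2(S\times E,\Q)$, which has dimension $12$. Cup product gives an isomorphism
\[
T\otimes H^1(S\times E,\Q)\cong H^3(S\times E,\Q)^{\tau}=H^3(X^{\vee},\Q),
\]
and the lift preserves both factors. This proves the first claim.

A nonzero power of $T_{\cO_X}$ acts by a unipotent operator whose logarithm has rank one. Suppose that $g_1\otimes g_2$ is unipotent, with $g_1\in\on{GL}_{12}$ and $g_2\in\on{GL}_2$. After rescaling, both $g_i$ are unipotent, and the logarithm is $\alpha\otimes1+1\otimes\beta$ with $\alpha,\beta$ nilpotent. If $\beta=0$, its rank is even. If $\beta\neq0$, it is conjugate to the block matrix $\left(\begin{smallmatrix}\alpha&1\\0&\alpha\end{smallmatrix}\right)$, whose rank is at least $12$. In neither case is the rank one.
\end{proof}

\section{The N\'eron-Severi Lie algebra}

For an ample class $h$, let $e_h$ be cup product with $h$, and let $f_h$ be the dual Lefschetz operator. This is the unique operator that forms an $\mathfrak{sl}_2$-triple with $e_h$ and the grading operator. The operators $e_h$ and $f_h$ generate $\mathfrak{g}_{\on{NS}}(X)$. Tensor products with line bundles show that $e_D\in\lgeq(X)$ for every divisor class $D$. So (L) says that $f_h\in\lgeq(X)$ for every ample $h$.

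\begin{lemma}\label{Lcy}
Conjecture (L) holds for Calabi-Yau threefolds.
\end{lemma}

\begin{proof}
By (\ref{incl}) and proposition \ref{dense}, the algebra $\lgeq(X)$ contains $\mathfrak{sp}(H^{\on{ev}})\oplus0$. The operator $f_h$ vanishes on $H^3$ because $H^1=0$. On $H^{\on{ev}}$, both $e_h$ and the grading operator are skew-adjoint for the Mukai pairing. By its uniqueness, so is $f_h$.
\end{proof}

For the remaining cases we use equivariant versions of the arguments for abelian varieties and K3 surfaces in \cite{GLO,Lun}.

\begin{lemma}\label{Lquot}
Let $A$ be an abelian variety of dimension $g\geq1$, let $S$ be a point or a projective K3 surface, and let $G$ be a finite group acting freely on $\widetilde{X}=S\times A$. Then $\mathfrak{g}_{\on{NS}}(X)\subset\lgeq(X)$ for $X=\widetilde{X}/G$.
\end{lemma}

\begin{proof}
Automorphisms of $S\times A$ preserve the product decomposition (\cite{Bea83b}), so $G$ acts on each factor. Let $\pi:\widetilde{X}\to X$ be the quotient map. An ample class on $X$ pulls back to a sum $h_S+h_A$ of $G$-invariant ample classes on the factors. Its dual Lefschetz operator is the restriction of $f_{h_S}\otimes1+1\otimes f_{h_A}$ to $H^*(X,\Q)=H^*(\widetilde{X},\Q)^G$. We show that each summand lies in $\lgeq(X)$.

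Let $K$ be the kernel of an autoequivalence of $D^b(\widetilde{X})$, linearized for the diagonal action of $G$. By \cite{Plo}, there is an autoequivalence of $D^b(X)$ whose kernel $\overline{K}$ satisfies
\[
(\pi\times\pi)^*\overline{K}\cong\bigoplus_{\gamma\in G}(\gamma,1)^*K.
\]
The projection formula shows that it acts on $H^*(X,\Q)$ by the restriction of the action of $K$. So it is enough to construct linearized kernels on each factor, and to take their external product with the structure sheaf of the diagonal of the other factor.

If $S$ is a K3 surface, the twist along $\cO_S$ has the linearized kernel $\mathcal{I}_{\Delta}[1]$. It acts on $H^0\oplus H^2\oplus H^4$ by $s(r,c,t)=(-t,c,-r)$, and we compute
\[
s\,e_{h_S}s^{-1}(r,c,t)=-(h_S\cdot c,\ t\,h_S,\ 0)=-\tfrac{1}{2}(h_S^2)\,f_{h_S}(r,c,t).
\]
The class $h_S$ descends to a rational divisor class on $X$, and $\lgeq(X)$ is normalized by $\Geq(X)$. Hence $\lgeq(X)$ contains the first summand.

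On $A$ the group $G$ acts by affine maps. Its linear part $G_0$ acts on $A\times\widehat{A}$, and the rigidified Poincar\'e bundle is $G_0$-linearized. Let $\mathcal{F}:D^b(\widehat{A})\to D^b(A)$ be the Fourier transform. By \cite{Muk}, it carries tensor product to convolution, up to a shift. On cohomology it maps $H^2(\widehat{A},\Q)$ isomorphically to $H^{2g-2}(A,\Q)$, compatibly with Hodge classes.

Thus $\widehat{h}=\mathcal{F}^{-1}(h_A^{g-1})$ is a $G_0$-invariant rational divisor class. Taking the tensor product of the $G_0$-translates of a line bundle, we find a linearized line bundle $M$ whose class is a positive multiple of $\widehat{h}$. Convolution with $\mathcal{F}(M)$ is then an autoequivalence of $D^b(A)$. Its kernel is $d^*\mathcal{F}(M)$, where $d(x,y)=y-x$. This kernel is $G$-linearized, because $d$ intertwines the diagonal affine action with the linear action.

On cohomology this autoequivalence acts by $\pm\exp(m\theta)$, where $m\neq0$ and $\theta$ is Pontryagin product with $h_A^{g-1}$. In real linear coordinates with $h_A=\sum dx_i\wedge dy_i$, the operator $\theta$ is a nonzero multiple of contraction with $\sum\partial_{x_i}\wedge\partial_{y_i}$, hence of $f_{h_A}$. The square of the descended autoequivalence is therefore unipotent, and its logarithm is a nonzero multiple of the second summand.
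\end{proof}

\begin{proof}[Proof of theorem \ref{lunts}]
The second statement is lemma \ref{Lquot} with $S$ a point. Let $X$ be a threefold with trivial canonical bundle. By the Beauville-Bogomolov decomposition (\cite{Bea83a}), it has a finite \'etale Galois cover that is simply connected, or an abelian threefold, or the product of a K3 surface and an elliptic curve. In the first case $H^1(X,\cO_X)=0$ and lemma \ref{Lcy} applies. In the other two cases we use lemma \ref{Lquot}.
\end{proof}

\end{document}
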